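# The liquid–vapour line of planar lattice gases without particle–hole symmetry ends at a critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study attractive two-state models on planar lattices with square or hexagonal symmetry. No symmetry between the two states is assumed. We show that the set of interactions for which two phases coexist at some chemical potential is open, and that the density gap tends to zero at its boundary. There the Gibbs measure is unique, the influence of boundary conditions lies between two power laws, and the compressibility is infinite. This applies to the triangular lattice gas with pair and triplet interactions. The proof has two ingredients:

- a Russo–Seymour–Welsh estimate that does not compare the two colours;
- a renormalization inequality, modelled on the alternative of Duminil-Copin, Sidoravicius and Tassion for the random-cluster model, for a crossing cost optimized over the chemical potential.

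## 1 Introduction

### 1.1 Motivation

In the picture that goes back to van der Waals, liquid and vapour coexist along a line in the plane of temperature and chemical potential. The line stops at a critical point, where the two densities merge and the compressibility diverges.

The two extremes of this picture are well understood. Pirogov–Sinai theory [PS] constructs the line at low temperature, and Dobrushin's criterion [Dob] gives uniqueness at high temperature. Neither says how the line stops. It could stop with a non-zero density gap, or run into a third phase.

For the nearest-neighbour lattice gas, the question is answered by the Lee–Yang theorem [LY] and the exact solution of the Ising model. Both rely on the symmetry between particles and holes. The classical asymmetric examples of Widom and Rowlinson [WR] and Mermin [Mer] have a hidden symmetry which locates the line. A three-body term generally leaves no such symmetry. To our knowledge, the existence of a critical endpoint of the line was then open, even for a small three-body term.

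Duminil-Copin, Sidoravicius and Tassion [DST] proved that a critical planar random-cluster model has only two possible behaviours. Either circuits occur with uniformly positive probability under adverse boundary conditions, or their probability collapses and two phases coexist. Their argument moves the adverse boundary close to a crossing, which compares the cost of crossings at two scales. We use this idea to show that coexistence can be certified at a single scale, without knowing at which chemical potential it occurs. Openness, and then criticality of the endpoint, follow.

### 1.2 Definition of the models and main statements

#### 1.2.1 The triangular lattice gas

Consider spins $\sigma_v=\pm1$ (particle or hole) on the triangular lattice, with formal weight
$$\exp\Big(J\sum_{\text{edges}}\sigma_u\sigma_v+K\sum_{\text{triangles}}\sigma_u\sigma_v\sigma_w+h\sum_v\sigma_v\Big).$$
For $J>2|K|$ the model is attractive, and has a maximal and a minimal Gibbs measure $\mu_h^+$ and $\mu_h^-$. Define the *density gap*
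$$\Delta(J,K):=\sup_{h\in\mathbb R}\big(\mu^+_h[\sigma_0=+]-\mu^-_h[\sigma_0=+]\big).$$

**Theorem 1.** *On the cone $\{J>2|K|\}$, the following holds.*

1. *The function $\Delta$ is continuous. In particular, the set $\{\Delta>0\}$ is open.*
2. *On $\{\Delta>0\}$, there is exactly one field $h_c(J,K)$ with several Gibbs measures, and $h_c$ is continuous.*
3. *Let $(J_*,K_*)$ be a point of the cone on the boundary of $\{\Delta>0\}$. Then $h_c$ is bounded near $(J_*,K_*)$. At each of its limit points $h_*$, the Gibbs measure is unique and $\sum_v\mathrm{Cov}(\sigma_0,\sigma_v)=\infty$.*

Along a ray $\{(\beta J,\beta K):\beta>0\}$ of the cone, $\Delta$ vanishes for small $\beta$ by [Dob] and is positive for large $\beta$ by [PS]. Every ray therefore contains a point as in item 3.

#### 1.2.2 An alternative for attractive planar models

Let $e_1=(1,0)$, and let $e_2$ be the unit vector at angle $\pi/2$ or $\pi/3$ from $e_1$. Let $\Gamma$ be the group of isometries preserving $\mathbb Ze_1+\mathbb Ze_2$. Fix a $\Gamma$-invariant triangulation $\mathbb T$ of the plane in which every mirror of $\Gamma$ is a union of edges. Fix also a $\Gamma$-invariant set of vertices $V_0$ such that no two vertices outside $V_0$ are adjacent. One may take all vertices.

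An *interaction* is a $\Gamma$-invariant family $w=(w_t)$ of positive functions of the three spins of each triangle $t$. The model with field $h$ has formal weight
$$\prod_t w_t(\sigma)\cdot\exp\Big(h\sum_{v\in V_0}\sigma_v\Big).$$
We always assume that $w$ is *attractive*: the conditional probability of $\{\sigma_v=+\}$ is non-decreasing in the other spins. Set $\|w-w'\|:=\max|\log w_t-\log w'_t|$. This class contains, for instance, the Ising ferromagnets on $\mathbb Z^2$ in a periodic field having the symmetries of a square (add an independent spin in each face).

We write $[a,b]\times[c,d]$ for the parallelogram in the basis $(e_1,e_2)$, and $\Lambda_n:=[-n,n]^2$. For a colour $s=\pm$, an *$s$-path* is a path of $\mathbb T$ all of whose spins equal $s$. For $a<b$, let
$$\mathcal A^s(a,b):=\{\text{no }(-s)\text{-path joins }\Lambda_a\text{ to }\partial\Lambda_b\}.$$
This is the event that an $s$-circuit separates the two sides of the annulus. Let $\mu^\pm_{\Lambda_n}$ be the measures with constant boundary conditions, and set
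$$\delta_n:=\max_{v\in\Lambda_1}\big(\mu^+_{\Lambda_n}[\sigma_v=+]-\mu^-_{\Lambda_n}[\sigma_v=+]\big).$$
An integer $n$ is *admissible* if $n\in6\mathbb N$ and $n\ge504$.

**Theorem 2.** *There are absolute constants $\alpha,c_1,C_1,M_0>0$ such that, for every attractive $w$, the following are equivalent.*

- **P1** *(Uniqueness) For every $h$, $\mu_h^+=\mu_h^-$.*
- **P2** *(Polynomial mixing) For every $h$ and $n\ge2$, $\delta_n\le C_1n^{-\alpha}$.*
- **P3** *(No pair of rigid phases) There is no $h$ for which, for some $c,C>0$, both colours $s$, all $v\in\Lambda_1$ and all $N,\rho\ge2$,*
$$\mu^{-s}_{\Lambda_N}[\text{the }s\text{-cluster of }v\text{ has diameter}\ge\rho]\le C\exp(-c\rho^{1/3}).\tag{1}$$
- **P4** *(Bounded cost) The crossing cost $\Xi_n(w)$ of Section 3.3 is at most $M_0$ for every admissible $n$.*
- **P5** *(RSW for one colour) For every $h$ and admissible $n$, there is a colour $s$ such that $\mathcal A^s(6n,18n)$ has probability at least $c_1$ under all boundary conditions on the annulus between $\partial\Lambda_{6n}$ and $\partial\Lambda_{18n}$.*

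#### 1.2.3 The endpoint of the coexistence line

Let $\mathcal O$ be the set of attractive interactions for which **P1** fails. Let $\Delta(w)$ be the supremum of $\mu_h^+[\sigma_v=+]-\mu_h^-[\sigma_v=+]$ over $h$ and $v$.

**Theorem 3.**

1. *The set $\mathcal O$ is open among attractive interactions. Each $w\in\mathcal O$ has exactly one field $h_c(w)$ with $\mu^+\neq\mu^-$. The function $h_c$ and the marginals of $\mu^\pm_{h_c}$ are continuous on $\mathcal O$.*
2. *If $w_*\notin\mathcal O$, then $\Delta(w)\le C\|w-w_*\|^{\alpha/(2+\alpha)}$, where $C$ depends only on $\mathbb T$.*
3. *If $w_*\in\partial\mathcal O$, then $h_c$ is bounded near $w_*$. Let $h_*$ be one of its limit points. At $(w_*,h_*)$ the Gibbs measure is unique, and there is $c>0$ such that:*
   - *(a) $c/n\le\delta_n\le C_1n^{-\alpha}$ for all $n\ge2$;*
   - *(b) $\mu^\tau_{\Lambda_{18n}}[\mathcal A^s(3n,18n)]\ge c$ for both colours, all admissible $n$ and all boundary conditions $\tau$;*
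   - *(c) $\sum_{u\in\Lambda_1}\sum_v\mathrm{Cov}(\sigma_u,\sigma_v)=\infty$.*

*Remark.* We do not prove that $\mathcal O$ meets each temperature ray in an interval. The theorem describes every endpoint of the coexistence set. The exponent $1/3$ in (1) is not optimal.

### 1.3 Earlier work

Georgii and Higuchi [GH] used planar percolation to show that several two-state models have at most two phases. Their models have a symmetry that exchanges the colours, possibly after a translation. The same holds for the antiferromagnet in a field, studied recently in [JL], and for the extension of [DST] to the loop $O(n)$ model in [DGPS].

The closest work is that of Duminil-Copin and Tassion [DT]. They removed self-duality from [DST] for the random-cluster model on graphs with square symmetry, and suggested that their method applies to site models. Gunaratnam, Krachun and Panagiotis [GKP] used it to construct a tricritical point of the Blume–Capel model.

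Several devices below come from these papers. The slit domain and the pushing of boundary conditions are from [DST]. Costs per unit length, the replacement of self-duality by a third path, and the comparison of the costs of the two colours follow [DT]. Our addition is to run the renormalization on the *optimized* cost $\Xi_n$, with a field that changes from one scale to the next. This produces the coexistence field as an output, gives a criterion that is open in the interaction, and covers hexagonal symmetry.

## 2 Preliminaries

### 2.1 Domains, monotonicity and duality

A *domain* $D$ is a finite union of triangles of $\mathbb T$. The measure $\mu_D^\tau$ has spins $\tau$ on the set $\partial D$ of boundary vertices. We also allow domains on a cylinder, and domains in which further vertices are declared to be boundary vertices. Finally we allow rectangles slit along a line of edges. Each vertex of the slit other than its tip is then split into two boundary vertices.

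We use the following standard facts; see [GHM]. The measures $\mu_D^\tau$ have the Markov property and satisfy the FKG inequality. They increase with $\tau$ and $h$, and when additional spins are pinned to $+$. Flipping all spins preserves the class of models, so each statement below also holds with the colours exchanged.

If $D$ has $N$ triangles, replacing $w$ by $w'$ multiplies every probability by a factor in
$$\big[e^{-2N\|w-w'\|},\,e^{2N\|w-w'\|}\big].\tag{2}$$

The pressure is convex in $h$. At a point of differentiability, $\mu^+$ and $\mu^-$ have the same marginals on $V_0$ [LM]. They then coincide, since they are ordered and all neighbours of a vertex outside $V_0$ lie in $V_0$. Consequently,
$$\mu_h^+\preceq\mu_{h'}^-\qquad\text{whenever }h<h'.\tag{3}$$

Suppose that the boundary of a triangulated disc is cut into four arcs, consecutive arcs sharing an endpoint. A path joining one pair of opposite arcs meets every path joining the other pair. Moreover, exactly one of two things happens: a $+$ path joins the first pair, or a $-$ path joins the second. We call this *duality*. The notation $A\leftrightarrow B$ means that a $+$ path joins $A$ to $B$ in the domain under consideration.

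### 2.2 Exploring a cluster

Let $A\subset\partial D$. Let $\mathsf C$ be the set of vertices joined to $A$ by a $-$ path in $D$, and let $\sigma^A$ be obtained from $\sigma$ by flipping $\mathsf C$ to $+$.

**Lemma 4.** *Under $\mu_D^\tau$, conditionally on $\mathsf C$, the configuration $\sigma^A$ dominates $\mu_D^{\tau'}$, where $\tau'$ equals $+$ on $A$ and $\tau$ elsewhere.*

*Proof.* The value of $\mathsf C$ is determined by the spins on $\partial D$, on $\mathsf C$ and on the neighbours of $\mathsf C$. Let $U$ be the set of remaining vertices. No vertex of $U$ is adjacent to $\mathsf C$, so the conditional law on $U$ is the Gibbs law with boundary condition $\sigma^A$. Outside $U$, the configuration $\sigma^A$ equals $+$ in the interior of $D$ and is at least $\tau'$ on $\partial D$. Monotonicity gives the claim. ∎

Take $A=\partial D$. Let $G$ be an event determined by $\mathsf C$ on which $\mathsf C$ avoids a set $\Lambda$, and let $E$ depend on the spins in $\Lambda$. Lemma 4 gives
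$$\mu_D^\tau[E\cap G]\ge\mu_D^\tau[G]\,\mu_D^+[E]\ \text{ if $E$ is increasing},\qquad \mu_D^\tau[E\cap G]\le\mu_D^\tau[G]\,\mu_D^+[E]\ \text{ if $E$ is decreasing}.\tag{4}$$

## 3 Proof of Theorem 2

### 3.1 Easy implications

***P5** implies **P2**.* Suppose that the colour given by **P5** is $+$. Let $v\in\Lambda_1$, and work under $\mu^-_{\Lambda_{18n}}$. Given $\mathcal A^+(6n,18n)$, the probability of $\{\sigma_v=+\}$ is at least $\mu^+_{\Lambda_{18n}}[\sigma_v=+]$, by (4). Given the complement, it is at least
$$\mu^-_{\Lambda_{6n}}[\sigma_v=+]\ge\mu^+_{\Lambda_{18n}}[\sigma_v=+]-\delta_{6n}.$$
Hence $\delta_{18n}\le(1-c_1)\delta_{6n}$. The colour $-$ is treated in the same way. Since $\delta_n$ is non-increasing, **P2** follows.

***P2** implies **P1**.* The ordered measures $\mu^\pm$ have equal marginals.

***P1** implies **P3**.* If (1) held and $\mu^+=\mu^-$, a crossing of $\Lambda_N$ by either colour would have probability tending to $0$. This contradicts duality.

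It remains to prove **P3** ⇒ **P4** and **P4** ⇒ **P5**.

### 3.2 A crossing estimate

Let $D$ be a disc whose boundary arcs are, in cyclic order, $A_1,B,A_2,T$, and set $A=A_1\cup A_2$. Let $I$ and $I'$ be disjoint sub-arcs of $B$, adjacent to $A_1$ and $A_2$ respectively. For $E\subset\partial D$, let $\mu^E$ denote the measure with $+$ on $E$ and $-$ on the rest of $\partial D$.

Let $S$ be the event that some $+$ path from $B$ to $T$ has a cluster that avoids $A\cup I\cup I'$. Let $\mathsf C^-$ be the set of vertices joined to $A$ by $-$ paths, and $\mathsf C^+$ the set of vertices joined to $A\cup I\cup I'$ by $+$ paths.

**Lemma 5.** *Assume that*
$$\mu^{(B\cup T)\setminus A}[B\leftrightarrow T]\le\mu^A[A_1\leftrightarrow A_2].\tag{5}$$
*Let $F\subset\{I\leftrightarrow T\}\cap\{I'\leftrightarrow T\}$ be determined by $\mathsf C^-$, and also by $\mathsf C^+$. Then, for every $\tau$,*
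$$\mu_D^\tau[F\cap S]\le\mu_D^\tau[F\cap\{I\leftrightarrow I'\}].$$

*Proof.* Let $g$ be the right side of (5). On $S$, the connection $B\leftrightarrow T$ survives when $\mathsf C^+$ is flipped to $-$. Lemma 4 with the colours exchanged and (5) give $\mu_D^\tau[F\cap S]\le g\,\mu_D^\tau[F]$.

By Lemma 4 again, given $F$, we have $A_1\leftrightarrow A_2$ in $\sigma^A$ with probability at least $g$. We claim that $I\leftrightarrow I'$ in $\sigma$ in that case. Otherwise, by duality, a $-$ path joins the arc between $I$ and $I'$ to $A_1\cup T\cup A_2$. Its cluster cannot meet $A_1$, because $I\leftrightarrow T$. It cannot meet $A_2$, because $I'\leftrightarrow T$. So the path ends on $T$ and is not flipped. It then prevents $A_1\leftrightarrow A_2$ in $\sigma^A$, a contradiction. ∎

By duality, the events $\{I\leftrightarrow T\}$ and $\{I'\leftrightarrow T\}$ are determined by $\mathsf C^-$. They are clearly determined by $\mathsf C^+$.

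Now let $H\ge84$ and $m=\lfloor H/84\rfloor\ge H/168$. Consider the band $\mathbb R\times[0,H]$, either in the plane or modulo $We_1$ with $W\ge5H$. For integers $a<b$, let $\langle a,b\rangle$ be the part of the band between the *vertical* lines of abscissae $a$ and $b$. These lines are mirrors of $\Gamma$. Let $I_j$ be the segment $[4mj-m,4mj+m]$ of the base.

Let $\nu$ be a measure that satisfies the FKG inequality, is Gibbs inside the band, and is invariant under translation by $e_1$ and under reflection in the vertical axis. Let $p$ be the probability that, within $\langle-17m,17m\rangle$, a $+$ path joins $I_0$ to the top, left or right side. Let $X$ be the event that, within $\langle-2H,2H\rangle$, a $+$ path joins a vertex of the base of abscissa at most $m$ to one of abscissa at least $3m$.

**Lemma 6.** $\nu[X]\ge p^3/216$.

*Proof.* Let $p'$ be the probability of reaching the top, and $p''$ that of reaching the right side. By symmetry, $\max(p',p'')\ge p/3$. Each of the three events $I_0\leftrightarrow I_1$, $I_1\leftrightarrow I_2$, $I_0\leftrightarrow I_2$ in $\langle-H,H\rangle$ has probability at most $\nu[X]$.

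*Case 1: $p'\ge p/3$.* Let $D$ be the rhombus $[25m-H,25m]\times[0,H]$. It contains $\langle-17m,25m\rangle$ and lies in $\langle-H,H\rangle$. Let $T$ be its top side and $B$ the segment $[-m,9m]$ of its base, and take $I=I_0$, $I'=I_2$. Condition (5) follows from monotonicity and the reflection of the rhombus in its diagonal.

By FKG, all three segments $I_0,I_1,I_2$ are joined to $T$ with probability at least $p'^3$. Suppose in addition that $I_1$ is joined neither to $I_0$ nor to $I_2$. Then the cluster of the path from $I_1$ avoids $A$, since it would otherwise cross one of the other two paths. So $S$ occurs. Lemma 5 with $F=\{I_0\leftrightarrow T\}\cap\{I_2\leftrightarrow T\}$ gives $p'^3\le3\nu[X]$.

*Case 2: $p''\ge p/3$.* Let $Q=\langle-19m,17m\rangle$. Let $\ell$ be its axis of symmetry, of abscissa $-m$, and let $Q'=\langle-m,17m\rangle$ be its right half. Let $E$ be the event that $I_0$ and $I_1$ are both joined in $Q$ to the right side, and that $I_2$ is joined in $Q'$ to $\ell$.

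The first two connections have probability at least $p''$ each. The segment $I_2$ is centred in $Q'$, and is joined to one of the two vertical sides of $Q'$ with probability at least $p''$. By symmetry the third connection has probability at least $p''/2$. Thus $\nu[E]\ge p''^3/2$.

Let $Y$ be the highest vertex of $\ell$ joined to $I_2$ in $Q'$. For a vertex $y$ of $\ell$ other than its two ends, let $D_y$ be $Q$ slit along $\ell$ from $y$ to the top. Define its arcs as follows:

- $B$ is the segment $[-m,9m]$ of the base;
- $T$ is the left bank of the slit, including $y$;
- $A_1$ and $A_2$ are the remaining arcs, on the left and on the right. In particular, $A_2$ contains the right bank $T'$.

Take $I=I_0$ and $I'=I_2$. The mirror image $A_1'$ of $A_1$ in $\ell$ contains $B$. Therefore
$$\mu^{(B\cup T)\setminus A}[B\leftrightarrow T]\le\mu^{A_1'\cup T}[A_1'\leftrightarrow T]=\mu^{A_1\cup T'}[A_1\leftrightarrow T']\le\mu^A[A_1\leftrightarrow A_2],$$
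which is (5).

Set $F_y=\{Y=y\}\cap\{I_0\leftrightarrow T\text{ in }D_y\}$. This event is determined by $\mathsf C^+$. It is also determined by $\mathsf C^-$. Indeed, by duality in $Q'$, the vertex $Y$ is determined by the $-$ paths in $Q'$ starting from the top, the right side, or the base to the right of $I_2$, and these arcs lie in $A_2$. On $F_y$ we have $I_2\leftrightarrow T$, through $y$. So Lemma 5 applies to $F_y$.

Suppose that $E$ occurs and that no two of $I_0,I_1,I_2$ are joined in $Q$. Then $Y$ is not the bottom of $\ell$, which lies in $I_0$. Nor is it the top, since the path from $I_0$ to the right side would then meet the path from $I_2$ to $Y$.

Stop the paths from $I_0$ and $I_1$ when they first hit the slit or the right side. They cannot end on $A_2$ without meeting the path from $I_2$ to $Y$, so they end on $T$. As in Case 1, $F_Y\cap S$ occurs. The events $F_y$ are disjoint, so Lemma 5 gives $\nu[E]\le4\nu[X]$. Hence $\nu[X]\ge p''^3/8\ge p^3/216$. ∎

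### 3.3 The cost of a crossing and its renormalization

We work modulo $We_1$, where $W$ is a factorial. Write $[a,b]$ for the cylinder $\mathbb R\times[a,b]$, and $\mathbf P^s_{[a,b]}$ for the measure with both boundary circles, or *walls*, of colour $s$. Let $\mathcal H^s[c,d]$ be the event that no $(-s)$-path joins the two walls of $[c,d]$.

The event $X$ prevents $-$ paths from joining the segment $[m,3m]$ to the top. The base is covered by at most $85W/H$ segments of length $2m$. Lemma 6 and the FKG inequality therefore give, in the setting of that lemma,
$$\nu\big[\mathcal H^+[0,H]\big]\ge(p^3/216)^{85W/H},\qquad\nu\big[\mathcal H^-[0,H]\big]\ge(1-p)^{85W/H}.\tag{6}$$

For $W\ge12n$, define the costs
$$\kappa^s_n:=-\frac1W\log\mathbf P^{-s}_{[0,3n]}\big[\mathcal H^s[n,2n]\big],\qquad x_n^s:=n\kappa_n^s .$$
By monotonicity, $\mathcal H^s[n,2n]$ has probability at least $e^{-\kappa^s_nW}$ under any boundary conditions on $[0,3n]$. In particular $\kappa_n^s$ is non-increasing in $n$. Moreover $x_n^+$ is non-increasing in $h$, and $x_n^-$ is non-decreasing.

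Consider the rhombus $[0,H]^2$ with colour $-s$ on its closed top and bottom sides, and colour $s$ on the rest of its boundary. Let $g_H^s$ be the probability that an $s$-path joins the left and right sides. Cutting the cylinder into rhombi gives
$$\mathbf P^{-s}_{[0,H]}\big[\mathcal H^s[0,H]\big]\le(g_H^s)^{\lfloor W/H\rfloor}.\tag{7}$$
The diagonal reflection, monotonicity in the four corner spins and duality give
$$g_H^++g_H^-\le1.\tag{8}$$
Taking $H=3n$, we obtain $\max_sx_n^s\ge\frac14\log2\ge\frac16$.

If all spins of $V_0$ in $[n,2n]$ are $+$, then $\mathcal H^+[n,2n]$ occurs. So $x_n^+\to0$ as $h\to+\infty$, uniformly in $W$ and locally uniformly in $w$. Likewise $x_n^-\to0$ as $h\to-\infty$. There is therefore a field at which $x_n^+=x_n^-$. We call such a field *balanced at scale $n$*, and denote the common value by $\Xi_{n,W}$. By monotonicity in $h$,
$$\Xi_{n,W}=\max_h\min_sx_n^s=\min_h\max_sx^s_n\ge\tfrac16.\tag{9}$$
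Finally, set $\Xi_n(w):=\limsup_{W\to\infty}\Xi_{n,W}$. By (2), $\Xi_n$ is a continuous function of $w$.

The next lemma moves a wall. We have no control on the colour for which this is possible.

**Lemma 7.** *There is an absolute $c_0>0$ with the following property. For $k\ge84$ and $W\ge5k$, there is a colour $u$ such that, for every $l\ge3$, on $[0,lk]$ with bottom wall $u$ and arbitrary top boundary,*
$$\mathbf P\big[\mathcal H^u[(l-2)k,(l-1)k]\big]\ge c_0^{\,lW/k}.$$
*The same holds, for the same $u$, with top and bottom exchanged.*

*Proof.* Consider $[0,3k]$ with walls of opposite colours. By (6), applied to the band $[k,2k]$, there is a colour $u$ for which $\mathcal H^u[k,2k]$ has probability at least $c_0^{W/k}$. The rotation by $\pi$ lies in $\Gamma$, so it does not matter which wall carries $u$.

In $[0,lk]$, let $E_j=\mathcal H^u[jk,(j+1)k]$. The event $E_0$ is certain. For $j+3\le l$, apply Lemma 4 in $[jk,(j+3)k]$ to the $(-u)$-cluster of the bottom circle. This cluster determines $E_j$, and on $E_j$ it does not reach height $(j+1)k$. Hence $\mathbf P[E_{j+1}\mid E_j]\ge c_0^{W/k}$, and we conclude by induction. ∎

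**Lemma 8.** *Suppose that $x_L^{-s}\ge\frac16$ and $\max(84,L/2187)\le H\le L$. In any cylinder of height at most $L$ with walls of colour $s$, the event $\mathcal H^s$ for a band of height $H$ has probability at least $e^{-CW/H}$, where $C$ is absolute.*

*Proof.* Say $s=+$. Translate the cylinder into $[L,2L]$. By monotonicity, it is enough to bound the probability under $\nu=\mathbf P^+_{[0,3L]}$. The event $\mathcal H^-$ for the band implies $\mathcal H^-[L,2L]$, so it has probability at most $e^{-W/6L}$. The second bound in (6) gives $p\ge1-e^{-H/510L}$, and the first bound gives the claim. ∎

**Proposition 9.** *There is an absolute $M_0\ge1$ with the following property. Let $n$ be admissible and $W\ge12\cdot729n$. Suppose that $\min_sx^s_{729n}\ge\frac16$ and $\max_sx_n^s\ge M_0$. Then*
$$\min_sx^s_{27n}\ge3\max_sx^s_n.$$

*Proof.* Lemma 8 applies to both colours with $L=729n$. Below, $C$ denotes absolute constants.

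*Step 1: comparing the colours.* We show that, for $k\in\{n/3,27n\}$ and both colours $s$,
$$\kappa_{3k}^{-s}\le2\kappa_k^s+C/n.\tag{10}$$
Work under $\mathbf P^{-s}_{[0,9k]}$. By Lemma 8, $\mathcal H^{-s}[3k,6k]$ has probability at least $e^{-CW/n}$. Given the spins in $[3k,6k]$, the events $\mathcal H^s[k,2k]$ and $\mathcal H^s[7k,8k]$ are independent, and each has probability at least $e^{-\kappa_k^sW}$. By (4), the intersection of the three events has probability at most
$$\mathbf P^s_{[k,8k]}\big[\mathcal H^{-s}[3k,6k]\big]\le e^{-\kappa^{-s}_{3k}W}.$$
This proves (10). Since $\kappa^s_{3k}\le\kappa_k^s$, it follows that
$$\max_s\kappa^s_{3k}\le2\min_s\kappa^s_k+C/n.\tag{11}$$

*Step 2: comparing the scales.* Set $k=n/3$ and $N=81n$. Let $u$ be the colour given by Lemma 7 at scale $k/2$, and let $s=-u$. We show that
$$\kappa^s_k\le2\kappa^s_N+C/n.\tag{12}$$
Work under $\mathbf P^u_{[0,9N]}$. The event $\mathcal H^s[N,2N]\cap\mathcal H^s[7N,8N]$ has probability at least $e^{-2\kappa_N^sW}$. By (4) and Lemma 8, the event $E=\mathcal H^s[4N,4N+k]$ then has conditional probability at least $e^{-CW/n}$. Thus
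$$\mathbf P^u_{[0,9N]}[E]\ge e^{-(2\kappa_N^s+C/n)W}.$$
Now condition only on the spins in $[4N,4N+k]$, and apply Lemma 7 from below and from above. With conditional probability at least $e^{-CW/n}$, both $\mathcal H^u[4N-k,4N-k/2]$ and $\mathcal H^u[4N+3k/2,4N+2k]$ occur. By (4), these two events and $E$ occur together with probability at most
$$\mathbf P^u_{[4N-k,4N+2k]}[E]=e^{-\kappa_k^sW}.$$
This proves (12).

*Step 3.* Apply (11) at scale $n/3$, then (12), then (11) at scale $27n$. We obtain
$$\max_s\kappa_n^s\le8\min_s\kappa^s_{27n}+C/n.$$
Equivalently, $\min_sx^s_{27n}\ge\frac{27}8(\max_sx_n^s-C)$. Take $M_0=\max(1,9C)$. ∎

### 3.4 P3 implies P4

Suppose that $\Xi_n(w)>M_0$ for some admissible $n$. We construct a field at which (1) holds, with constants depending only on $n$ and $\mathbb T$. Set $n_j=27^jn$. Fix $i\ge2$, and choose $W\ge n_i!$ with $\Xi_{n,W}>M_0$.

*Going up.* For $j=0,\dots,i-2$ in turn, apply Proposition 9 at scale $n_j$, with a field balanced at scale $n_{j+2}$. By (9), its hypotheses hold and $\Xi_{n_{j+1},W}\ge3\,\Xi_{n_j,W}$. Hence $\Xi_{n_j,W}\ge3^jM_0$ for $j\le i-1$.

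*Going down.* Now fix one field $h_i$, balanced at scale $n_i$. At this field, apply Proposition 9 at the scales $n_{i-2},n_{i-3},\dots,n_0$. At each step, the first hypothesis comes from the previous step (from balance, at the first step). The second comes from (9) and the bounds just proved. We find
$$\min_sx^s_{n_j}\ge3^j\qquad\text{at }h_i,\text{ for }1\le j\le i-1.\tag{13}$$
Since $x^\pm_{n_1}\ge3$ at $h_i$, the sequence $(h_i)$ is bounded. Let $h_\infty$ be a limit point.

*From cylinders to boxes.* Let $\rho\ge n$ be an integer, $r=2\rho$ and $d=\lfloor\rho/2\rfloor-1\ge\rho/4$. Let $a,b\in\Lambda_r$ be vertices lying on vertical lines whose abscissae are integers differing by $d$. Let $q$ be the $\mu^{-s}_{\Lambda_r}$-probability that an $s$-path joins $a$ to $b$.

Let $j\ge1$ be minimal with $n_j\ge2r$, so that $\rho\le n_j\le108\rho$. Take $i>j$; then $2d$ divides $W$. Reflect $\Lambda_r$ and the connection event repeatedly in the two vertical lines. This gives $W/d$ events, which together produce an $s$-circuit around the cylinder inside a band of height $n_j$. By FKG and monotonicity, $q^{W/d}\le\exp(-x^s_{n_j}W/n_j)$. With (13), this gives
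$$q\le\exp\big(-\tfrac1{432}(\rho/n)^{1/3}\big)\tag{14}$$
at $h_i$. By continuity, (14) also holds at $h_\infty$.

Finally, suppose that the $s$-cluster of $v\in\Lambda_1$ has Euclidean diameter in $[\rho,\rho+1)$. It lies in the interior of $\Lambda_r$, and its orthogonal projection on $e_1$ or on $e_2$ has length at least $\rho/2$. Up to the reflection exchanging $e_1$ and $e_2$, it therefore contains two vertices $a,b$ as above.

For given $a$ and $b$, this has $\mu^{-s}_{\Lambda_N}$-probability at most $q$. For $r\le N$ this follows from Lemma 4 in $\Lambda_r$, because the cluster survives when the $s$-cluster of $\partial\Lambda_r$ is flipped. For $r>N$ it follows from monotonicity. There are $O(\rho^4)$ pairs $(a,b)$. Summing (14) over pairs and over $\rho$ gives (1) at $h_\infty$. ∎

### 3.5 P4 implies P5

Let $n$ be admissible and $M=M_0+1$. Choose $W\ge72n$ with $\Xi_{n,W}\le M$, and a field $h_n$ at which $x_n^\pm\le M$. We prove that at $h_n$ the bound in **P5** holds for both colours. By monotonicity it then holds for $+$ when $h\ge h_n$, and for $-$ when $h\le h_n$. We treat the colour $+$.

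By (7), $g:=g^-_{5n}\ge e^{-10M}$. Set
$$R=[0,26n]\times[0,n],\qquad\overline R=[-5n,31n]\times[-2n,3n].$$
Let $a$ be the $\mu^-_{\overline R}$-probability that a $+$ path crosses $R$ from left to right. Let $F$ be the event that such a crossing exists, that no $+$ path in $\overline R$ joins the top side to height $2n$, and that none joins the bottom side to height $-n$.

*Claim. For every $\tau$, $\mu^\tau_{\overline R}[F]\le a/g^2$.*

Condition on the spins of $R$, and on the $+$ cluster of the top and bottom sides. These determine $F$. Flip that cluster to $-$. By Lemma 4, monotonicity and (8), with conditional probability at least $g^2$ the resulting configuration has no left–right $+$ crossing in either of the rhombi
$$[-5n,0]\times[-2n,3n]\quad\text{and}\quad[26n,31n]\times[-2n,3n].$$
On $F$, a $+$ path starting in $R$ is not flipped and does not reach the top or bottom. So in this case no $+$ path joins $R$ to $\partial\overline R$. By (4), the probability that $R$ is crossed and is not joined to $\partial\overline R$ is at most $a$. The claim follows.

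Now work on the cylinder $[-3n,4n]$, with any walls. The event $\mathcal H^+[0,n]$ has probability at least $e^{-MW/n}$. Given the spins in $[0,n]$, the events $\mathcal H^-[2n,3n]$ and $\mathcal H^-[-2n,-n]$ are independent, and each has probability at least $e^{-MW/n}$.

Together, these three events imply $F$ in each of $\lfloor W/36n\rfloor\ge W/72n$ translates of $\overline R$ with disjoint interiors. The claim gives
$$e^{-3MW/n}\le(a/g^2)^{\lfloor W/36n\rfloor},\qquad\text{so that}\qquad a\ge e^{-236M}.$$

Place $R$ at $[-13n,13n]\times[12n,13n]$, and take its four images under the rotation by $\pi$ and the exchange of $e_1$ and $e_2$. The corresponding copies of $\overline R$ lie in the annulus of **P5**, and the four long crossings imply $\mathcal A^+(6n,18n)$. By FKG, **P5** holds with $c_1=e^{-944M}$. This completes the proof of Theorem 2. ∎

## 4 Proof of Theorem 3

### 4.1 Openness and continuity

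By Theorem 2, $\mathcal O$ is the union of the open sets $\{\Xi_n>M_0\}$ over admissible $n$. So $\mathcal O$ is open.

Let $w\in\mathcal O$, and let $h_c$ be a field at which (1) holds. As in Section 3.1, $\mu^+\ne\mu^-$ at $h_c$. For $h>h_c$, (3) gives $\mu_h^-\succeq\mu^+_{h_c}$, so $\mu_h^-$ has no infinite $-$ cluster. Applying (4) in larger and larger boxes gives $\mu_h^-\succeq\mu_h^+$, so the Gibbs measure is unique at $h$. The case $h<h_c$ is symmetric. Thus $h_c$ is the only field with coexistence.

Couple $\mu^\pm_{\Lambda_{n+r}}$ monotonically. The two configurations differ at a given vertex of $\partial\Lambda_n$ with probability at most $\delta_r$. Hence, for a constant $C_{\mathbb T}$ depending only on $\mathbb T$ and all $n,r\ge2$,
$$\delta_{n+r}\le C_{\mathbb T}\,n\,\delta_n\,\delta_r .\tag{15}$$
This is the usual finite-size criterion for attractive systems [MO]. If $C_{\mathbb T}n\delta_n<1$ for some $n$, then $\delta_r$ decays exponentially. For fixed $n\ge4$, $\delta_n\to0$ as $|h|\to\infty$, locally uniformly in $w$. So $h_c$ is locally bounded on the closure of $\mathcal O$.

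Let $w_k\to w$ in $\mathcal O$. For large $k$, (1) holds at $(w_k,h_c(w_k))$ with constants independent of $k$, because the same scale $n$ can be used in Section 3.4. These finite-volume bounds pass to any limit point of $h_c(w_k)$. That limit point must therefore be $h_c(w)$, and $h_c$ is continuous.

By (4), for $v\in\Lambda_1$,
$$0\le\mu^-[\sigma_v=+]-\mu^-_{\Lambda_N}[\sigma_v=+]\le\mu^-[v\leftrightarrow\partial\Lambda_N].$$
By (1), the right side tends to $0$ locally uniformly on $\mathcal O$ at $h=h_c$. The marginals of $\mu^-_{h_c}$ are thus continuous, and so are those of $\mu^+_{h_c}$. This proves item 1.

If $w_*\notin\mathcal O$, then **P2** and (2) give, for all $n\ge2$,
$$\Delta(w)\le\sup_h\delta_n(w,h)\le C_1n^{-\alpha}+Cn^2\|w-w_*\|.$$
Optimizing over $n$ proves item 2.

### 4.2 The endpoint is critical

Let $(w_*,h_*)$ be as in item 3. Since $\mathcal O$ is open, $w_*$ satisfies **P1**–**P5**. Let $\mu$ be the unique Gibbs measure at $h_*$.

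*Proof of (a).* The upper bound is **P2**. If $C_{\mathbb T}n\delta_n<1$ for some $n$, the same inequality holds in a neighbourhood of $(w_*,h_*)$. By (15) there is no coexistence in that neighbourhood, contrary to the choice of $(w_*,h_*)$.

*Proof of (b).* Fix an admissible $n$. Let $s$ be the colour given by **P5**, and let $u=-s$. Let $E$ be the event that a $u$-path joins $\Lambda_{3n}$ to $\partial\Lambda_{6n}$.

We first show that $\mu^u_{\Lambda_{18n}}[E]\ge\varepsilon:=9^{-144}$. A $u$-path from $\Lambda_1$ to $\partial\Lambda_N$ produces a self-avoiding sequence of $l\ge cN/n$ neighbouring points of $3n(\mathbb Ze_1+\mathbb Ze_2)$, starting at $0$, around each of which a translate of $E$ occurs. There are at most $8^l$ such sequences. In each of them, at least $l/144$ of the translates of $\Lambda_{18n}$ have disjoint interiors. If the bound failed, the path would have $\mu^u_{\Lambda_N}$-probability at most $(8/9)^l$. By (4), $\delta_N$ would decay exponentially, contradicting (a).

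Let $E'$ be an event that depends on $\Lambda_{6n}$ and is increasing in the colour $u$. By **P5** and (4), for every $\tau$,
$$c_1\,\mu^\tau_{\Lambda_{18n}}[E']\le\mu^\tau_{\Lambda_{18n}}[E'\cap\mathcal A^s(6n,18n)]\le\mu^s_{\Lambda_{18n}}[E'].\tag{16}$$
Taking $E'=E$ and $\tau=u$ gives $\mu[E]\ge c_1\varepsilon$.

By symmetry, $[-6n,6n]\times[3n,6n]$ is then crossed from bottom to top by a $u$-path with $\mu$-probability at least $c_1\varepsilon/4$. Its base is covered by boundedly many translates of $I_0$, for $H=3n$. So the quantity $p$ of Lemma 6, for the colour $u$, is bounded below by an absolute constant.

By Lemma 6 and FKG, with probability bounded below no $s$-path crosses any of the four images of this parallelogram the short way. Hence $\mu[\mathcal A^u(3n,6n)]\ge c$. Applying (16) to this event, and averaging over $\tau$ under $\mu$, gives $\mu^s_{\Lambda_{18n}}[\mathcal A^u(3n,6n)]\ge c_1c$. Together with **P5** and monotonicity, this proves (b).

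*Proof of (c).* Let $\eta_v=\mathbf 1_{\sigma_v=+}$. Let $Z$ be the sum of the $\eta_v$ over the interior vertices of $\Lambda_{3n}$, and let $\mathcal F$ be generated by all other spins. The events $\mathcal A^\pm(3n,18n)$ belong to $\mathcal F$. By (4), monotonicity and (a),
$$\mu[Z\mid\mathcal A^+(3n,18n)]-\mu[Z\mid\mathcal A^-(3n,18n)]\ge n^2\delta_{19n}\ge cn.$$
By (b), both events have probability bounded below. Therefore $\mathrm{Var}(\mu[Z\mid\mathcal F])\ge c'n^2$.

On the other hand, this variance is the sum over pairs $a,b$ of $\mathrm{Cov}(\mu[\eta_a\mid\mathcal F],\mu[\eta_b\mid\mathcal F])$. Each term is at most $\mathrm{Cov}(\eta_a,\eta_b)$, by the conditional FKG inequality. It is also at most $\delta_k$ when $a\in\Lambda_{3n-k}$. If the sum in (c) were finite, dominated convergence would give
$$\sup_a\sum_b\min\big(\mathrm{Cov}(\eta_a,\eta_b),\delta_k\big)\longrightarrow0\qquad\text{as }k\to\infty.$$
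The variance would then be $o(n^2)$, a contradiction. ∎

## 5 Proof of Theorem 1

Share each pair term equally between its two triangles. A triangle with $k$ plus spins then has weight $W_k$, where
$$W_0W_2/W_1^2=e^{2J-4K}>1,\qquad W_1W_3/W_2^2=e^{2J+4K}>1.$$
Consider the polynomial
$$(W_0W_2-W_1^2)z^2-(W_0W_3-W_1W_2)z+(W_1W_3-W_2^2).$$
It is positive at $0$ and at infinity, and negative at $W_1/W_0$. Its roots thus satisfy $0<r_-<W_1/W_0<r_+$. It follows that
$$W_k=\alpha_+r_+^k+\alpha_-r_-^k\qquad(0\le k\le3),$$
with $\alpha_\pm>0$. All four numbers $\alpha_\pm,r_\pm$ depend continuously on $(J,K)$.

Let $\mathbb T$ be the barycentric subdivision of the triangular lattice. Its edges cover the mirrors of $\Gamma$. Place a spin $s$ at the centre of each triangle, with weight $\alpha_sr_s^k$. Place an independent spin at the midpoint of each edge. Let $V_0$ consist of the original vertices and the midpoints.

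Since $r_+>r_-$, the centre spins are coupled ferromagnetically to the corners. This defines an attractive interaction $w(J,K)$, continuous in $(J,K)$. Summing out the added spins gives back the original model with the same $h$.

Given the original spins, the added spins are independent. Hence the Gibbs measures of the two models correspond bijectively, and the correspondence preserves the order. Items 1 and 2, and the first assertions of item 3, follow from Theorem 3.

The midpoint spins are uncorrelated with all other spins. The conditional mean of a centre spin is an increasing function of its three corners. By Newman's covariance inequality for positively associated variables [New], a covariance between distinct spins that involves centres is at most a constant times the sum of the covariances involving their corners. The divergence in Theorem 3(c) therefore implies $\sum_v\mathrm{Cov}(\sigma_0,\sigma_v)=\infty$ for the original spins. ∎
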